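\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title[Distinct fields generated by values of algebraic functions]{Almost all values of an algebraic function generate distinct number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
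\subjclass[2020]{11R09, 11N32, 11D45, 12E25}

\begin{document}

\begin{abstract}
Let $f\in\Z[x]$ be separable of degree at least $2$. We show that there are $N+o(N)$ distinct fields among $\Q(\sqrt{f(1)}),\dots,\Q(\sqrt{f(N)})$, as conjectured by Cutter, Granville and Tucker. We prove the same asymptotic formula for the fibres of any cover of the line over a number field, apart from the radicals of linear polynomials, for which it fails. The proof does not need squarefree values of polynomials. It rests on the fact that pairs of polynomial values which share a large prime factor cannot concentrate in a sparse union of residue classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quadratic fields}
The field $\Q(\sqrt n)$ depends only on the squarefree part of $n$. Hence the list $\Q(\sqrt1),\dots,\Q(\sqrt N)$ contains $(6/\pi^2+o(1))N$ distinct fields, and a positive proportion of its entries are repetitions. If $n$ is replaced by a non-linear polynomial, one expects repetitions to become rare. Our first result confirms this.

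\begin{theorem}\label{thm:quadratic}
Let $f\in\Z[x]$ be separable with $\deg f\geq2$. Then, as $N\to\infty$,
\[
\#\bigl\{\Q(\sqrt{f(n)}):1\leq n\leq N\bigr\}=N+o(N).
\]
\end{theorem}

This was conjectured by Cutter, Granville and Tucker \cite{CGT}, who proved it for $\deg f=2$ and deduced it in general from the $abc$ conjecture; see also Poonen \cite{Poo}. The role of $abc$ is to show that $f(n)$ seldom has a large square factor. Unconditionally, this is available when the irreducible factors of $f$ have degree at most $3$, by work of Hooley \cite{Hoo}, and irreducible quartics are treated in the recent preprint \cite{OAI}. For general $f$, the best bound we have found in the literature is the one of Bilu and Luca \cite{BL1}, who obtain $N/(\log N)^{1-\eta}$ distinct fields for a small $\eta>0$.

\subsection{Fibres of covers}
Let $K$ be a number field, let $C$ be a smooth projective geometrically irreducible curve over $K$, and let $t\in K(C)$ have degree at least $2$. For each $n\in\N$ choose $P_n\in C(\overline\Q)$ with $t(P_n)=n$, and put $K_n=K(P_n)$. Hilbert's irreducibility theorem says that $[K_n:K]=\deg t$ for almost all $n$. It does not say how many of these fields are distinct.

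Dvornicich and Zannier \cite{DZ} proved, for $K=\Q$, that there are $\gg N/\log N$ distinct fields among $K_1,\dots,K_N$. The bound of Bilu and Luca quoted above holds in the same generality, and their \emph{Weak Diversity Conjecture} \cite{BL1} predicts $\gg N$. This prediction was established when $t$ has a branch point of degree $2$ or $3$ \cite{DZ}, when $t$ has at least three distinct poles \cite{CZ}, and for geometrically abelian covers with rational branch points \cite{BL2}. Hasson and Obus \cite{HO} derived it from the $abc$ conjecture, and singled out quadratic covers as the hardest case. We obtain an asymptotic formula.

\begin{theorem}\label{thm:covers}
Assume that the set of finite branch points of $t$ does not consist of a single rational number. Then there are sets $\mathcal A_N\subset\{1,\dots,N\}$ with $\#\mathcal A_N=N+o(N)$ such that, for any distinct $n,m\in\mathcal A_N$, some prime number ramifies in $K_n$ but not in $K_m$. In particular, the fields $K_1,\dots,K_N$ have $N+o(N)$ distinct discriminants.
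\end{theorem}

\begin{remark}
The hypothesis is necessary. If the only finite branch point is $a/b$, with $a\in\Z$ and $b\in\N$, then $K(C)=K(u)$ with $t=a/b+cu^{\deg t}$ for some $c\in K^*$. The fibres over $n$ and $m$ are then isomorphic whenever $bm-a=(b+1)^{\deg t}(bn-a)$, which gives $\gg N$ repetitions.
\end{remark}

The excluded covers are easy to treat directly, so we also have the following.

\begin{corollary}\label{cor:weak}
For every $K$, $C$ and $t$, there are $\gg N$ distinct fields among $K_1,\dots,K_N$.
\end{corollary}

\subsection{A reformulation in terms of prime divisors}
These results come from a theorem about polynomials. Let $F\in\Z[x]$ be separable, and write $F=F_1\cdots F_k$ with each $F_i\in\Z[x]$ irreducible over $\Q$. Fix integers $e_1,\dots,e_k\geq2$ and $p_0\geq1$. For $F(n)\neq0$ we define
\begin{equation}\label{def:S}
S(n)=\{p>p_0:\ e_i\nmid\nu_p(F_i(n))\text{ for some }i\}.
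\end{equation}
In the applications, the primes in $S(n)$ are forced to ramify in $K_n$. Let $G\in\Z[x]$ be non-constant. We call $(n,m)\in\Z^2$ \emph{trivial} if $m=\lambda n+\mu$ for some $\lambda,\mu\in\Q$ such that $F(x)$ divides $G(\lambda x+\mu)$ in $\Q[x]$.

\begin{theorem}\label{thm:main}
Assume that $\deg F\geq2$. Then all but $o(N)$ integers $n\in[1,N]$ have the following property: if $m\in[1,N]$ is an integer and every prime in $S(n)$ divides $G(m)$, then $(n,m)$ is trivial.
\end{theorem}

\begin{example}
Let $f,g\in\Z[x]$ be separable of degree at least $2$.
\begin{enumerate}
\item Taking $F=G=f$ shows that $f(1),\dots,f(N)$ have $N+o(N)$ distinct radicals. (The trivial pairs for $F=G$ are listed in \S\ref{sec:proofcovers}.)
\item Suppose that $f(x)\nmid g(\lambda x+\mu)$ for all $\lambda\in\Q^*$ and $\mu\in\Q$. Taking $F=f$, $G=g$ and $e_i=2$ shows that only $o(N)$ fields occur both as $\Q(\sqrt{f(n)})$ and as $\Q(\sqrt{g(m)})$ with $n,m\leq N$.
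\end{enumerate}
\end{example}

The proof plays the small primes in $S(n)$ against the large ones. For each small prime $r$, the condition that $r\in S(n)$ implies $r\mid G(m)$ excludes some residue classes of $(n,m)$. Finitely many such conditions confine $(n,m)$ to a periodic set of arbitrarily small density. This is not enough by itself, since we are looking for $N$ pairs among $N^2$. However, the part of a sparse periodic set inside a box of side $N$ lies on a curve whose degree is a small multiple of $N$. A large prime dividing $F(n)$ and $G(m)$ makes $(n,m)$ congruent to a pair $(\alpha,\beta)$ of roots of $F$ and $G$. That prime therefore divides the value at $(\alpha,\beta)$ of an equation of the curve. If this value is non-zero and not too large, there are few such primes.

\subsection{Outline of the paper}
In \S\ref{sec:aux} we construct the curve just described and deal with the non-vanishing problem. In \S\ref{sec:large} we show that $S(n)$ usually contains boundedly many primes whose product is larger than $N$. These two sections are independent, and they are combined in \S\ref{sec:proof} to prove Theorem \ref{thm:main}. The results on number fields are deduced in \S\ref{sec:fields}.

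\subsection{Notation and conventions}
We write $\nu_p$ for the $p$-adic valuation, extended to $\overline\Q_p$ with $\nu_p(p)=1$. For $P\in\Z[x]$, the number of roots of $P$ modulo $q$ is $\rho_P(q)$. We use two standard facts: $\sum_p\rho_P(p)/p$ diverges if $P$ is non-constant, and $\rho_P(p^j)\ll_P1$ if $P$ is separable. The \emph{$y$-smooth part} of a non-zero integer $a$ is $\prod_{p\leq y}p^{\nu_p(a)}$. For $\mathbf h\in\Z^2$ we put $|\mathbf h|=\max(|h_1|,|h_2|)$.

\section{Large primes and sparse congruence conditions}\label{sec:aux}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:aux}
Let $L$ be a number field, and let $A\geq1$, $0<\epsilon\leq10^{-3}$ and $W\in\N$. Let $X$ be sufficiently large in terms of these data. Let $\Omega\subset\Z^2$ be a union of at most $\epsilon^4W^2$ cosets of $W\Z^2$. Let $\boldsymbol\xi\in L^2$ and $\Delta\in\N$ be such that $\Delta\boldsymbol\xi\in\OO_L^2$, and such that $\Delta$ and all conjugates of $\xi_1,\xi_2$ have modulus at most $X^A$. Assume that
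\begin{equation}\label{eq:nondeg}
\mathbf h\cdot\boldsymbol\xi\notin\Z\quad\text{for all }\mathbf h\in\Z^2\text{ with }0<|\mathbf h|\leq2/\epsilon.
\end{equation}
Let $\mathcal P$ be the set of primes $p>X$, not dividing $\Delta$, for which there are a prime $\fp\mid p$ of $L$ and a point $\mathbf z\in\Omega\cap[0,X]^2$ with $\mathbf z\equiv\boldsymbol\xi\bmod\fp$. Then
\[
\#\mathcal P\ll_{L,A}\epsilon X.
\]
\end{theorem}

\subsection{Interpolation in the plane}
We need two geometric lemmas. Sharper statements in the spirit of the first are due to Ellia and Peskine \cite{EP}. The second intersects a curve with its translates, as in the theory of interpolation on group varieties \cite{Mas}.

\begin{lemma}\label{lem:interp}
Let $R\in\N$ and let $U\subset\CC^2$ be finite and non-empty. Suppose that, for every $e$, each irreducible curve of degree $e$ contains at most $Re$ points of $U$. Then every function $U\to\CC$ is the restriction of a polynomial of degree at most $6R$.
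\end{lemma}

\begin{proof}
Let $P\neq0$ vanish on $U$ and have minimal degree $d_1$. By minimality, $P$ is squarefree and $d_1(d_1+1)/2\leq\#U\leq Rd_1$, so $d_1<2R$. Let $f_i$ be an irreducible factor of $P$, of degree $e$. The polynomials of degree at most $2R$, taken modulo $f_i$, form a space of dimension $e(4R+3-e)/2>Re$. So some $P_i$ of degree at most $2R$, not divisible by $f_i$, vanishes on $U\cap\{f_i=0\}$. The polynomial $P'=\sum_iP_iP/f_i$ vanishes on $U$, is coprime to $P$, and has degree $d_2\leq4R$.

The homogenisations of $P$ and $P'$ define a finite complete intersection in $\mathbb P^2$ containing $U$. Let $\mathcal I$ be its ideal sheaf. The Koszul resolution embeds $H^1(\mathcal I(6R))$ in $H^2(\OO(6R-d_1-d_2))=0$. Hence restriction of forms of degree $6R$ to this scheme, and so to $U$, is surjective.
\end{proof}

\begin{lemma}\label{lem:grid}
Let $U\subset\CC^2$ lie in a union of $k$ translates of $\Gamma=\{0,W,\dots,(J-1)W\}^2$. Then an irreducible curve $\mathcal C$ of degree $e\geq2$ contains at most $k+2eJ\sqrt k$ points of $U$.
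\end{lemma}

\begin{proof}
Partition the $s$ points of $U\cap\mathcal C$ into classes of sizes $s_1,\dots,s_k$, each lying in one translate of $\Gamma$. The difference of two points in the same class is one of at most $4J^2$ vectors $\mathbf v$. If $\mathbf v\neq0$ then $\mathcal C+\mathbf v\neq\mathcal C$, because $\mathcal C$ is not a line. By B\'ezout's theorem, $\mathbf v$ is then the difference of at most $e^2$ ordered pairs of points of $\mathcal C$. Thus $s^2/k\leq\sum_is_i^2\leq s+4J^2e^2$, which gives the claim.
\end{proof}

\subsection{The proof of Theorem \ref{thm:aux}}
We may assume that $\Omega\neq\emptyset$, so that $W\geq\epsilon^{-2}$. Put
\[
Z_0=\Omega\cap[0,2X]^2,\qquad T=\boldsymbol\xi+\bigl(W\Z^2\cap[0,X]^2\bigr),\qquad J=\lfloor2X/W\rfloor+1\leq3X/W.
\]
Then $\#Z_0\leq9\epsilon^4X^2$ and $\#T\geq X^2/W^2$. Moreover $Z_0\cap T=\emptyset$, by \eqref{eq:nondeg}. We shall find a polynomial of degree $O(\epsilon X)$, with controlled coefficients, which vanishes on $Z_0$ but not on all of $T$.

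\subsubsection{Rich lines}
Call a line \emph{rich} if it contains more than $\epsilon X+1$ points of $Z_0$. The primitive direction vector $\mathbf v$ of a rich line satisfies $|\mathbf v|\leq2/\epsilon$, so at most $9/\epsilon^2$ directions occur. Parallel lines are disjoint, so there are at most $9\epsilon^3X$ rich lines in each direction, and at most $81\epsilon X$ in total. Each has an equation $\mathbf h\cdot\mathbf x-c=0$ with integer coefficients, where $0<|\mathbf h|\leq2/\epsilon$ and $|c|\leq8X/\epsilon$. Let $\Pi$ be the product of these linear polynomials. By \eqref{eq:nondeg}, $\Pi$ has no zero in $T$.

Let $Z$ be the set of points of $Z_0$ which lie on no rich line, and put $U=Z\cup T$. A line contains at most $\epsilon X+X/W+2\leq3\epsilon X$ points of $U$. By Lemma \ref{lem:grid} with $k\leq2\epsilon^4W^2$, an irreducible curve of degree $e\geq2$ contains at most $k+9\epsilon^2Xe\leq3\epsilon Xe$ points of $U$. Lemma \ref{lem:interp} therefore shows that every function on $U$ is interpolated by a polynomial of degree at most
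\[
d=6\lceil3\epsilon X\rceil\leq20\epsilon X<X.
\]

\subsubsection{A lattice of integer-valued polynomials}
Following an idea of Fel'dman \cite{Fel}, we use the basis $\binom{x_1}i\binom{x_2}j$, $i+j\leq d$, in place of monomials. This saves a factor $\log X$ in the exponent of \eqref{eq:mink} below, and the argument depends on that saving. Give the real polynomials of degree at most $d$ the Euclidean norm for which this basis is orthonormal. Let $\Lambda$ be the lattice of integral combinations of the basis which vanish on $Z$. It has rank $r\leq X^2$. By the interpolation property, evaluation is a surjection
\begin{equation}\label{eq:onto}
\Lambda\otimes\CC\longrightarrow\CC^T.
\end{equation}

The lattice $\Lambda$ is cut out by $\#Z$ independent linear equations with integer coefficients. The equation attached to $\mathbf z\in Z$ has coefficient vector of norm at most
\[
\sum_{i,j}\binom{z_1}i\binom{z_2}j\leq2^{4X}.
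\]
A primitive lattice and its orthogonal lattice have the same determinant, so Hadamard's inequality gives $\det\Lambda\leq2^{4X\#Z}$. By Minkowski's second theorem, the successive minima of $\Lambda$ satisfy
\begin{equation}\label{eq:mink}
\lambda_1\cdots\lambda_r\leq r^{r/2}\det\Lambda\leq\exp(X^3).
\end{equation}
All $\lambda_i$ are at least $1$, so at most $X^2/(\epsilon\log X)$ of them exceed $X^{\epsilon X}$. Once $\log X>W^2/\epsilon$, this number is less than $\#T$. The elements of $\Lambda$ of norm at most $X^{\epsilon X}$ then span a subspace of codimension less than $\#T$, which cannot lie in the kernel of \eqref{eq:onto}. Hence there are $P\in\Lambda$ and $\mathbf v\in W\Z^2\cap[0,X]^2$ with
\[
\|P\|\leq X^{\epsilon X},\qquad P(\boldsymbol\xi+\mathbf v)\neq0.
\]

\subsubsection{Conclusion of the proof}
The polynomial $Q=d!\,P\,\Pi$ has integer coefficients, vanishes on $Z_0$, and has degree at most $101\epsilon X$. Therefore
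\[
\omega=\Delta^{\deg Q}Q(\boldsymbol\xi+\mathbf v)
\]
is a non-zero element of $\OO_L$. Under any complex embedding of $L$, the value at $\boldsymbol\xi+\mathbf v$ of a basis polynomial has modulus at most $(3X^A)^d$, and that of a linear factor of $\Pi$ has modulus at most $X^{A+1}$. Also $d!\leq X^d$. It follows that
\[
\log|N_{L/\Q}(\omega)|\ll_{L,A}\epsilon X\log X.
\]
Now let $p\in\mathcal P$, with $\fp$ and $\mathbf z$ as in the theorem. Since $\Omega$ is periodic, $\mathbf z+\mathbf v\in Z_0$. So $Q(\boldsymbol\xi+\mathbf v)\equiv Q(\mathbf z+\mathbf v)=0\bmod\fp$, and $p$ divides $N_{L/\Q}(\omega)$. As all these primes exceed $X$, we get $X^{\#\mathcal P}\leq|N_{L/\Q}(\omega)|$. \qed

\section{Large divisors of polynomial values}\label{sec:large}

Throughout this section $\deg F\geq2$, the set $S(n)$ is given by \eqref{def:S}, and
\[
Y=N\sqrt{\log N}.
\]
We ignore the finitely many $n$ with $F(n)=0$. Implied constants may depend on $F$, $p_0$ and the $e_i$. The following result is our substitute for the squarefree sieve.

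\begin{proposition}\label{prop:large}
For every $\tau>0$ there is $\eta\in(0,1/2]$ such that the following holds for large $N$. For all but $\tau N$ integers $n\in[1,N]$, there are a prime $p\in S(n)$ and a product $q$, possibly empty, of distinct primes in $S(n)\setminus\{p\}$, each exceeding $N^\eta$, such that
\[
q\leq N^{1-\eta}\qquad\text{and}\qquad pq>Y.
\]
\end{proposition}

The main task is to show that $F(n)$ is rarely a perfect power times an integer of size about $N$. We factorise in a number field and apply the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. This combination has been used for power-free values by Reuss \cite{Reu} and in \cite{OAI}.

\subsection{An application of the determinant method}
We quote a bound for curves which is uniform in the coefficients.

\begin{lemma}[Browning--Heath-Brown]\label{lem:curve}
Let $\Phi\in\CC[x,y]$ be irreducible, of total degree at most $d$ and of degree $r\geq1$ in $y$. For $2\leq B_1\leq B_2$ and $\epsilon>0$, the number of integer zeros of $\Phi$ with $|x|\leq B_1$ and $|y|\leq B_2$ is $O_{d,\epsilon}(B_1^{1/r}B_2^\epsilon)$.
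\end{lemma}

\begin{proof}
If $\Phi$ is proportional to an integer polynomial, this follows from \cite[Thm.~1]{BH}; the affine form is recorded in \cite[\S3]{CD}. Otherwise the integer zeros also lie on a different conjugate curve, and there are at most $d^2$ of them.
\end{proof}

For the rest of this subsection, fix an algebraic integer $\theta$ of degree $D\geq4$, a prime $\ell$, and $c\in(0,1)$. Implied constants may depend on these. Put $E=\Q(\theta)$, and write $\delta_1,\dots,\delta_D$ for the images of $\delta\in E$ under the complex embeddings of $E$. For a large parameter $H$, we call $\delta\in\OO_E$ \emph{admissible} if $cH\leq|\delta_i|\leq H$ for all $i$.

\begin{proposition}\label{prop:det}
There are $O(H^{D-1/5})$ integers $x\in[1,H^D]$ for which
\begin{equation}\label{eq:power}
(x-\theta)\delta^{\ell-1}=\gamma^\ell
\end{equation}
has a solution with $\delta$ admissible and $\gamma\in\OO_E$.
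\end{proposition}

There are about $H^D$ admissible $\delta$, so it does not suffice to treat them one at a time. We nevertheless begin with a bound for a single $\delta$.

\begin{lemma}\label{lem:fixed}
For each admissible $\delta$, equation \eqref{eq:power} is soluble for $O(H^{3/10})$ integers $x\in[1,H^D]$.
\end{lemma}

\begin{proof}
By Kummer theory, the functions $y_i=((x-\theta_i)\delta_i^{\ell-1})^{1/\ell}$ generate an extension of $\CC(x)$ with group $(\Z/\ell\Z)^D$. They are linearly independent, so $y_1+\dots+y_D$ has $\ell^D$ distinct conjugates. Its minimal polynomial $\Phi(x,z)$ is irreducible, has bounded degree, and has degree $\ell^D$ in $z$. A solution of \eqref{eq:power} gives the integer zero $(x,\Tr\gamma)$ of $\Phi$, of size $O(H^D)$. Since $D/\ell^D\leq1/4$, the result follows from Lemma \ref{lem:curve}.
\end{proof}

Next we treat $H^{1/2}$ values of $\delta$ at once. Fix an admissible $\delta^*$. By a \emph{solution} we now mean a solution of \eqref{eq:power} with $\delta$ admissible and
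\[
\delta=\delta^*+s,\qquad s\in\Z\cap[0,H^{1/2}],\qquad x\in\Z\cap[H^{D-1},H^D].
\]
We identify it with the point $(s,x,\gamma_1,\dots,\gamma_D)$ of the variety
\[
V:\quad y_i^\ell=(x-\theta_i)(s+\delta_i^*)^{\ell-1}\quad(1\leq i\leq D)\qquad\subset\mathbb A^{D+2}_\CC.
\]
The coordinate ring of $V$ is free over $\CC[s,x]$, with basis $\mathbf y^{\mathbf k}$ for $\mathbf k\in\{0,\dots,\ell-1\}^D$. The right-hand sides above are independent modulo $\ell$th powers, as their orders along $x=\theta_i$ show. Hence this ring is a domain and $V$ is an irreducible surface.

\begin{lemma}\label{lem:det}
The solutions lie on $O(1)$ irreducible curves in $V$, each of degree $O(1)$.
\end{lemma}

\begin{proof}
Put $u=s/H$ and $w=x^{-1/\ell}$. Then $0\leq u\leq H^{-\alpha}$ and $0<w\leq H^{-\beta}$, where $\alpha=1/2$ and $\beta=(D-1)/\ell$. Fix branches of
\[
g_i(u,w)=(1-\theta_iw^\ell)^{1/\ell}(\delta_i^*/H+u)^{1-1/\ell}.
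\]
These are holomorphic and $O(1)$ on a polydisc about the origin whose radius is independent of $H$ and $\delta^*$. Every solution satisfies $\gamma_i=\zeta_iH^{1-1/\ell}w^{-1}g_i(u,w)$ for some $\ell$th roots of unity $\zeta_i$. After splitting into $\ell^D$ classes, we may assume that the $\zeta_i$ are fixed.

Let $B$ be a large integer, and consider the $M=2DB^2\ell^D$ monomials
\[
s^ax^b\mathbf y^{\mathbf k},\qquad0\leq a<2DB,\quad0\leq b<B,\quad\mathbf k\in\{0,\dots,\ell-1\}^D.
\]
Let $\mathcal D$ be the determinant of their values at $M$ solutions. It is an algebraic integer. Any automorphism of $\overline\Q$ permutes the embeddings of $E$, and hence permutes the monomials. Therefore $\mathcal D^2\in\Z$.

Write $k_0=k_1+\dots+k_D$. At a solution, the value of $s^ax^b\mathbf y^{\mathbf k}$ is
\[
x^{B+D}H^{a+k_0(1-1/\ell)}\varphi(u,w),\qquad\varphi(u,w)=u^aw^{\ell(B+D-b)-k_0}\prod_i\bigl(\zeta_ig_i(u,w)\bigr)^{k_i},
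\]
where $\varphi$ is holomorphic and $O_B(1)$ on the polydisc. The mean value of $a$ is less than $DB$, and $x\leq H^D$. Hence
\[
|\mathcal D|\leq H^{M(2DB+D^2+\ell D)}|\mathcal D'|,
\]
where $\mathcal D'$ is the determinant of the values of the $M$ functions $\varphi$.

Expand these functions in Taylor series to a sufficiently high order, and use multilinearity. Terms in which a monomial $u^iw^j$ is repeated vanish. Thus $\mathcal D'\ll_BH^{-\Sigma}$, where $\Sigma$ is the least value of $\sum(\alpha i+\beta j)$ over sets of $M$ distinct pairs $(i,j)\in\Z_{\geq0}^2$. To bound $\Sigma$, replace each pair by the square $[i,i+1]\times[j,j+1]$. Among regions of area $M$ in the quadrant, the integral of the linear form $\alpha i+\beta j$ is least on the triangle where this form is at most $\sqrt{2\alpha\beta M}$. This gives
\[
\Sigma\geq\tfrac23M\sqrt{2\alpha\beta M}-\tfrac12M(\alpha+\beta).
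\]
Since $D\geq4$, we have $2\alpha\beta M=2D(D-1)\ell^{D-1}B^2\geq12D^2B^2$, and so $\Sigma\geq M(2.3DB-D)$. Fix $B$ with $0.3DB>D^2+\ell D+D$. Then $|\mathcal D|<1$ for large $H$, which forces $\mathcal D=0$.

It follows that some non-trivial linear combination of the $M$ monomials vanishes at all solutions in the class. This combination is not identically zero on $V$, so B\'ezout's theorem completes the proof.
\end{proof}

\begin{lemma}\label{lem:oncurves}
If $\delta^*\notin\Q+\Q\theta$, then the solutions give $O(H^{3/10})$ values of $x$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be one of the curves from Lemma \ref{lem:det}. By Lemma \ref{lem:fixed}, we may assume that $s$ and $x$ are both non-constant on $\mathcal C$. The functions $s$, $x$ and $z_j=\sum_i\theta_i^jy_i$, for $0\leq j<D$, are linear coordinates on $\mathbb A^{D+2}$. At a solution they take integer values of size $H^{O(1)}$.

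Suppose that one of $x,z_0,\dots,z_{D-1}$ does not lie in the subfield $\CC(s)$ of $\CC(\mathcal C)$. It is then related to $s$ by an irreducible polynomial of bounded degree, which has degree at least $2$ in that coordinate. Lemma \ref{lem:curve} with $B_1=H^{1/2}$ leaves $O(H^{3/10})$ values of $s$, and each gives $O(1)$ points of $\mathcal C$.

It remains to exclude the case $\CC(\mathcal C)=\CC(s)$. Here $x=\psi(s)$ for a rational function $\psi$ of degree $e\geq1$, and the equations of $V$ give
\begin{equation}\label{eq:div}
\operatorname{div}(\psi-\theta_i)\equiv[-\delta_i^*]-[\infty]\pmod\ell\qquad(1\leq i\leq D).
\end{equation}
The ramification indices of $\psi$ above $\theta_1,\dots,\theta_D,\infty$ add up to $(D+1)e$. By \eqref{eq:div}, at most $D+1$ of them equal $1$. The Riemann--Hurwitz formula yields
\[
2e-2\geq\tfrac12(D+1)(e-1),
\]
and $D\geq4$ forces $e=1$. Now \eqref{eq:div} shows that $\{\psi^{-1}(\theta_i),\psi^{-1}(\infty)\}=\{-\delta_i^*,\infty\}$ for every $i$. The points $\psi^{-1}(\theta_i)$ are distinct, so $\psi^{-1}(\infty)=\infty$. Hence $\psi^{-1}$ is affine and $\delta_i^*=-\psi^{-1}(\theta_i)$ for all $i$. Thus $\delta^*$ lies in the span of $1$ and $\theta$ in $E\otimes\CC\cong\CC^D$, contrary to the hypothesis.
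\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
We may assume that $x\geq H^{D-1}$. There are $O(H^2)$ admissible $\delta$ in $\Q+\Q\theta$, and by Lemma \ref{lem:fixed} they contribute $O(H^{2+3/10})$. For the others, choose a $\Z$-basis of $\OO_E$ whose first element is $1$. The coordinates of $\delta$ are $O(H)$. Fix all but the first, and cut the range of the first into intervals of length $H^{1/2}$. This covers the remaining admissible elements by $O(H^{D-1/2})$ sets $\delta^*+(\Z\cap[0,H^{1/2}])$, with $\delta^*$ admissible and outside $\Q+\Q\theta$. By Lemma \ref{lem:oncurves}, they contribute $O(H^{D-1/2+3/10})$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:large}}

\begin{lemma}\label{lem:dichotomy}
There is $\kappa>0$ such that, for all but $o(N)$ integers $n\in[1,N]$, either $S(n)$ contains a prime exceeding $Y$, or the $Y$-smooth part of $F(n)$ is at least $N^{1+2\kappa}$.
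\end{lemma}

\begin{proof}
Suppose that $S(n)$ contains no prime exceeding $Y$, and let $\ell_i$ be a prime factor of $e_i$. For large $N$ we have $|F_i(n)|=d_iy_i^{\ell_i}$, where $d_i$ is the $Y$-smooth part of $F_i(n)$ and $y_i\in\N$.

If all $F_i$ are linear, then $k\geq2$. The number of $n$ with $d_i\leq N^{2/3}$ is $\ll\sum_{d\leq N^{2/3}}(N/d)^{1/2}\ll N^{5/6}$. So $d_1d_2\geq N^{4/3}$, with $o(N)$ exceptions.

We may now assume that $D=\deg F_1\geq2$. If $D=2$ then $y_1=1$, because $Y^2>|F_1(n)|$. If $D=3$, we use Hooley's theorem that only $o(N)$ integers $n\leq N$ satisfy $p^2\mid F_1(n)$ for some $p>N$ (see \cite{Hoo}, and \cite{Hel} for a sharper bound). In both cases $d_1=|F_1(n)|\geq N^{3/2}$, with $o(N)$ exceptions.

Finally let $D\geq4$. Put $\ell=\ell_1$ and $\kappa=1/(15D)$, and suppose that $d_1<N^{1+2\kappa}$. Let $a$ be the absolute value of the leading coefficient of $F_1$, let $\theta$ be $a$ times a root of $F_1$, and put $x=an$. Then $\theta$ is an algebraic integer and $|N_{E/\Q}(x-\theta)|=a^{D-1}|F_1(n)|$. For $p>Y$, at most one prime ideal above $p$ divides $x-\theta$, and it has degree $1$. Hence
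\[
(x-\theta)=\mathfrak d\,\mathfrak y^\ell,\qquad N\mathfrak d\ll N^{1+2\kappa},
\]
for integral ideals $\mathfrak d$ and $\mathfrak y$. Write $\mathfrak y=\beta\mathfrak c$, with $\beta\in E^*$ and $\mathfrak c$ an integral ideal of bounded norm. Then $\delta=(x-\theta)\beta^{-\ell}$ lies in $\OO_E$ and has norm $O(N^{1+2\kappa})$.

We are free to multiply $\delta$ by the $\ell$th power of a unit, adjusting $\beta$ accordingly. By Dirichlet's unit theorem, we may therefore assume that $|\delta_i|\asymp|N_{E/\Q}(\delta)|^{1/D}$ for all $i$. Put $H=N^{(1+3\kappa)/D}$, and multiply $\delta$ by the largest $\ell$th power of a positive integer which keeps all $|\delta_i|$ at most $H$. Now $\delta$ is admissible, for a constant $c$ depending only on $E$ and $\ell$. The element $\gamma=\delta\beta$ satisfies \eqref{eq:power}, and so is integral. Since $x\leq H^D$, Proposition \ref{prop:det} bounds the number of such $n$ by
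\[
O(H^{D-1/5})=O\bigl(N^{1-1/(25D^2)}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
If $S(n)$ contains a prime $p>Y$, we take $q=1$. By Lemma \ref{lem:dichotomy}, we may thus assume that the $Y$-smooth part of $F(n)$ is at least $N^{1+2\kappa}$. For fixed $\sigma\in(0,1/2]$ and large $N$,
\[
\sum_{n\leq N}\sum_{p\leq N^\sigma}\nu_p(F(n))\log p\ll\sum_{p\leq N^\sigma}\Bigl(\frac{N\log p}p+\log N\Bigr)\ll\sigma N\log N.
\]
So we can choose $\sigma$ such that the $N^\sigma$-smooth part of $F(n)$ is at most $N^\kappa$ for all but $\tau N/3$ values of $n$. Next, the number of $n\leq N$ with $p^2\mid F(n)$ for some $p\in(N^\sigma,Y]$ is
\[
\ll\sum_{N^\sigma<p\leq Y}\Bigl(\frac N{p^2}+1\Bigr)=o(N).
\]
For every remaining $n$, the primes of $S(n)\cap(N^\sigma,Y]$ have product at least $N^{1+\kappa}>Y$. Multiply them together one at a time until the product first exceeds $Y$. Let $p$ be the last prime used and $q$ the product of the earlier ones, so that $q\leq Y<pq$.

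It remains to bound the number of $n$ with $q>N^{1-\eta}$, where $\eta\leq\sigma$. Since $q$ has at most $2/\sigma$ prime factors, $\rho_F(q)\ll_\sigma1$. By the upper bound sieve, for $y\geq N^\sigma$ there are $O_\sigma(y/\log N)$ integers up to $y$ with no prime factor at most $N^\sigma$. Summing over the squarefree $q$ of this kind, the number of such $n$ is at most
\[
\sum_{N^{1-\eta}<q\leq Y}\rho_F(q)\Bigl(\frac Nq+1\Bigr)\ll_\sigma\eta N+o(N).
\]
This is at most $\tau N/3$ if $\eta$ is small enough and $N$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Increasing $p_0$ shrinks $S(n)$ and so strengthens the theorem. We may therefore assume that no prime exceeding $p_0$ divides the discriminant of $F$ or the leading coefficient of $FG$. Call $(n,m)\in\N^2$ \emph{exceptional} if it is not trivial, $F(n)\neq0$, and every prime in $S(n)$ divides $G(m)$. We must show that the exceptional pairs in $[1,N]^2$ have $o(N)$ distinct first coordinates.

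\subsection{Small primes}

\begin{lemma}\label{lem:local}
For every $\epsilon>0$ there are $W\in\N$ and a union $\Omega_0$ of at most $\epsilon^4W^2$ cosets of $W\Z^2$ which contains all exceptional pairs.
\end{lemma}

\begin{proof}
Let $r>p_0$ be prime. An exceptional pair cannot satisfy both $\nu_r(F(n))=1$ and $r\nmid G(m)$. This excludes a proportion
\[
\frac{\rho_F(r)}r\Bigl(1-\frac1r\Bigr)\Bigl(1-\frac{\rho_G(r)}r\Bigr)
\]
of the classes modulo $r^2$. These proportions have a divergent sum. By the Chinese remainder theorem, we can take $W$ to be the product of $r^2$ over sufficiently many $r$.
\end{proof}

\begin{lemma}\label{lem:line}
The exceptional pairs in $[1,N]^2$ on a fixed line have $o(N)$ distinct first coordinates.
\end{lemma}

\begin{proof}
We may assume that the line is $m=\lambda n+\mu$ with $\lambda,\mu\in\Q$, and that $F(x)\nmid G(\lambda x+\mu)$. Then some $F_i(x)$ is coprime to $G(\lambda x+\mu)$. So there is $r_0\geq p_0$ such that no prime $r>r_0$ divides both $F_i(n)$ and $G(m)$ at an integer point of the line. An exceptional pair on the line must have $\nu_r(F_i(n))\neq1$ for all $r>r_0$. The set of such $n$ has upper density at most
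\[
\prod_{r>r_0}\Bigl(1-\frac{\rho_{F_i}(r)(r-1)}{r^2}\Bigr)=0.\qedhere
\]
\end{proof}

\subsection{Application of Theorem \ref{thm:aux}}
Fix $\tau>0$ and take $\eta$ from Proposition \ref{prop:large}. Then fix $\epsilon\in(0,10^{-3}]$ and take $W$ and $\Omega_0$ from Lemma \ref{lem:local}. Let $L$ be the splitting field of $FG$, and let $N$ be large in terms of all these choices.

Consider an integer $n\leq N$ which satisfies the conclusion of Proposition \ref{prop:large} and belongs to an exceptional pair $(n,m)$ with $m\leq N$. Choose one such $m$, one pair $p,q$ as in the proposition, and a prime $\fp\mid p$ of $L$. Then $pq$ divides both $F(n)$ and $G(m)$. Hence there are roots $\alpha$ of $F$ and $\beta$ of $G$ with $(n,m)\equiv(\alpha,\beta)\bmod\fp$. Write
\[
(n,m)=(a,b)+q\mathbf z,\qquad0\leq a,b<q,
\]
so that $q\mid F(a)$ and $q\mid G(b)$. We call $(q,a,b,\alpha,\beta)$ the \emph{type} of $n$.

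To each type we attach
\[
X=\frac Nq\geq N^\eta,\qquad\boldsymbol\xi=\Bigl(\frac{\alpha-a}q,\frac{\beta-b}q\Bigr),\qquad\Omega=\{\mathbf z\in\Z^2:(a,b)+q\mathbf z\in\Omega_0\},
\]
and we let $\Delta$ be $q$ times the absolute value of the leading coefficient of $FG$. Then $\Delta\boldsymbol\xi\in\OO_L^2$, the conjugates of $\xi_1,\xi_2$ are $O(1)$, and $\Delta\leq X^A$ with $A=2/\eta$. All prime factors of $q$ exceed $N^\eta$, so $\gcd(q,W)=1$. Thus $\Omega$ is a union of at most $\epsilon^4W^2$ cosets of $W\Z^2$. For every $n$ of this type we have
\begin{equation}\label{eq:type}
\mathbf z\in\Omega\cap[0,X]^2,\qquad\mathbf z\equiv\boldsymbol\xi\bmod\fp,\qquad p\nmid\Delta,\qquad p>X\sqrt{\log N}.
\end{equation}

Suppose first that $\boldsymbol\xi$ satisfies \eqref{eq:nondeg}. By Theorem \ref{thm:aux}, there are $O_\eta(\epsilon X)$ possibilities for $p$. Given $p$, the congruence $F(a+qz_1)\equiv0\bmod p$ has at most $\deg F$ solutions $z_1\in[0,X]$, since $p>X$. So $O_\eta(\epsilon N/q)$ integers $n$ have this type. All such types together contribute
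\[
\ll_\eta\epsilon N\sum_q\frac{\rho_F(q)\rho_G(q)}q\leq\epsilon N\prod_{N^\eta<r\leq N}\Bigl(1+\frac{\deg F\deg G}r\Bigr)\ll_\eta\epsilon N,
\]
where $r$ runs over primes.

Suppose instead that $\mathbf h\cdot\boldsymbol\xi\in\Z$ for some $\mathbf h$ with $0<|\mathbf h|\leq2/\epsilon$. By \eqref{eq:type}, the integer $\mathbf h\cdot(\mathbf z-\boldsymbol\xi)$ is divisible by $p$. It is also $O(X/\epsilon)$, which is smaller than $p$ for large $N$, so it vanishes. Multiplying by $q$ gives
\[
h_1n+h_2m=h_1\alpha+h_2\beta.
\]
Thus $(n,m)$ lies on one of $O_\epsilon(1)$ lines, and these do not depend on $N$, $q$, $a$ or $b$. By Lemma \ref{lem:line}, all types of this kind together contribute $o(N)$.

The number of first coordinates of exceptional pairs in $[1,N]^2$ is therefore at most
\[
\tau N+O_\eta(\epsilon N)+o(N).
\]
We divide by $N$ and let $N\to\infty$, then $\epsilon\to0$, and finally $\tau\to0$. \qed

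\section{Application to number fields}\label{sec:fields}

We return to a cover $t\colon C\to\mathbb P^1$ over $K$. By the Riemann--Hurwitz formula, $t$ has at least one finite branch point. Let $F_1,\dots,F_k\in\Z[x]$ be the distinct primitive minimal polynomials over $\Q$ of the finite branch points, and put $F=F_1\cdots F_k$. For each $i$, choose a branch point $\alpha_i$ with $F_i(\alpha_i)=0$, and a point $Q_i\in C(\overline\Q)$ above it with ramification index $e_i\geq2$.

Call $n\in\N$ \emph{regular} if $F(n)\neq0$ and the fibre $t^{-1}(n)$ is irreducible over $K$. The other integers lie in a thin subset of $K$, hence in a thin subset of $\Q$. So all but $O(N^{1/2})$ integers $n\leq N$ are regular \cite[Ch.~9]{Ser}.

\subsection{Ramification in fibres}
The next lemma is standard; see \cite{Bec}. Its use in diversity problems goes back to \cite{DZ}, and Bilu and Luca \cite{BL1} applied it with products of several primes. We include a proof of the form we need.

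\begin{lemma}\label{lem:ram}
There is $p_0$ such that the following hold for all primes $p>p_0$ and all regular $n$.
\begin{enumerate}
\item If $p$ ramifies in $K_n$, then $p\mid F(n)$.
\item If $e_i\nmid\nu_p(F_i(n))$ for some $i$, then $p$ ramifies in $K_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cover is finite \'etale over $K[t,1/F(t)]$. For large $p_0$, it extends to a finite \'etale cover over $\OO_K[1/p_0!][t,1/F(t)]$, and all $p>p_0$ are unramified in $K$. Specialising at $t=n$ gives (1).

For (2), let $\mathcal R=K[u_1,\dots,u_r]$ be the coordinate ring of $C\setminus t^{-1}(\infty)$. Expand the generators at $Q_i$ in the local parameter $s=(t-\alpha_i)^{1/e_i}$, say $u_j=\sum_{l\geq0}c_{j,l}s^l$. Since the $u_j$ embed the affine curve, we may assume that $c_{1,1}\neq0$. By Eisenstein's theorem, the $c_{j,l}$ lie in a number field $K'\supset K(\alpha_i)$ and are integral outside a fixed finite set of primes. Enlarge $p_0$ so that every $p>p_0$ is unramified in $K'$ and divides neither the discriminant nor the leading coefficient of $F$. Enlarge it further so that, at the primes above $p$, all $c_{j,l}$ are integral and $c_{1,1}$ is a unit.

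Suppose that $e_i\nmid\nu_p(F_i(n))$. Choose an embedding $\overline\Q\to\overline\Q_p$ under which $\nu_p(n-\alpha_i)=\nu_p(F_i(n))>0$. The series converge at $s=(n-\alpha_i)^{1/e_i}$, and define a homomorphism from $\mathcal R/(t-n)\cong K_n$ to $\overline\Q_p$. The image $\overline u_1$ of $u_1$ satisfies
\[
\nu_p(\overline u_1-c_{1,0})=\nu_p(F_i(n))/e_i\notin\Z.
\]
As $c_{1,0}$ lies in an unramified extension of $\Q_p$, the element $\overline u_1$ does not. Hence $p$ ramifies in $K_n$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:covers} and \ref{thm:quadratic}}\label{sec:proofcovers}
The hypothesis of Theorem \ref{thm:covers} says exactly that $\deg F\geq2$. We apply Theorem \ref{thm:main} with $G=F$ and with $p_0$ from Lemma \ref{lem:ram}.

We first list the trivial pairs. Suppose that $F(x)\mid F(\lambda x+\mu)$. If $\lambda=0$ then $F(\mu)=0$. Otherwise $x\mapsto\lambda x+\mu$ permutes the roots of $F$. There are at least two roots, so this map has finite order. As $\lambda\in\Q$, it is either the identity or $x\mapsto\mu_0-x$, where $\mu_0$ is twice the mean of the roots. Thus a trivial pair satisfies $F(m)=0$, or $m=n$, or $m+n=\mu_0$.

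Let $\mathcal A_N$ be the set of regular $n\leq N$ which exceed $\mu_0$ and have the property in Theorem \ref{thm:main}. Then $\#\mathcal A_N=N+o(N)$. Let $n,m\in\mathcal A_N$, and suppose that every prime ramified in $K_n$ also ramifies in $K_m$. By Lemma \ref{lem:ram}, every prime in $S(n)$ divides $F(m)$. So $(n,m)$ is trivial, and the list above forces $m=n$. This proves Theorem \ref{thm:covers}. Theorem \ref{thm:quadratic} is the case where $K=\Q$ and $C$ is the smooth projective model of $y^2=f(t)$. \qed

\subsection{Proof of Corollary \ref{cor:weak}}
By Theorem \ref{thm:covers}, we may assume that $F(x)=bx-a$ with $\gcd(a,b)=1$. A positive proportion of $n$ are regular and have $bn-a$ squarefree. For such $n$, Lemma \ref{lem:ram} shows that the primes $p>p_0$ ramified in $K_n$ are exactly those dividing $bn-a$. Hence $K_n$ determines $n$ up to $O(1)$ possibilities. \qed

\end{document}
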